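\documentclass[12pt]{amsart}
\usepackage[left=.9in,right=.9in,top=.9in,bottom=.9in]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\dH}{d_{\mathcal{H}}}
\newcommand{\dBM}{d_{\mathcal{BM}}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Optimal stability of the $p$-affine isoperimetric inequality]
{The optimal order of stability of the $p$-affine isoperimetric inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal order of stability of the $p$-affine isoperimetric inequality in $\mathbb{R}^n$, for all $n\geq2$ and $p\geq1$, without symmetry or smoothness assumptions. For fixed $p$, a convex body with deficit $\varepsilon$ is, after a linear transformation, at Hausdorff distance from the unit ball of order at most $\varepsilon^{1/2}$ if $n\leq4$, $(\varepsilon|\log\varepsilon|)^{1/2}$ if $n=5$, and $\varepsilon^{2/(n-1)}$ if $n\geq6$. Each of these orders is attained. We also find the optimal dependence on $p$. The endpoint $p=\infty$ is the Blaschke-Santal\'o inequality, for which the optimal order is $\varepsilon^{1/2}$ if $n=2$, $(\varepsilon|\log\varepsilon|)^{1/2}$ if $n=3$, and $\varepsilon^{2/(n+1)}$ if $n\geq4$.
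\end{abstract}

\maketitle

\section{Introduction}

We work in $\mathbb{R}^n$, $n\geq2$, and by a \emph{convex body} we mean a compact convex set with interior points. We write $V$ for volume, $B$ for the unit ball, and $\omega_n=V(B)$. If the origin is interior to a convex body $K$, then $K^\circ$ denotes the polar body. We call $K$ \emph{centered} if the origin is the centroid of $K$ or of $K^\circ$. The second alternative means that the origin is the Santal\'o point of $K$.

When the extremal bodies of a geometric inequality are known, one may ask how far from them a body can be if it misses equality by at most $\varepsilon$. This is the \emph{stability} problem; see H. Groemer \cite{Groemer}. The purpose of this paper is to solve it, up to constants depending only on the dimension, for the $p$-affine isoperimetric inequalities and the Blaschke-Santal\'o inequality.

Let the origin be interior to $K$. The outer unit normal $\mathbf{N}_K$ and the generalized Gauss curvature $\mathcal{K}$ exist almost everywhere with respect to the surface measure $\mu_{\partial K}$ of $\partial K$. The $p$-affine surface area, introduced for $p>1$ by E. Lutwak \cite{Lutwak} (see also D. Hug \cite{Hug}), is
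$$\Omega_p(K)=\int_{\partial K}\frac{\mathcal{K}^{\frac{p}{n+p}}}{\langle x,\mathbf{N}_K\rangle^{\frac{n(p-1)}{n+p}}}\,d\mu_{\partial K}.$$
We consider the $GL(n)$ invariant ratios
$$\I_p(K)=\frac1{\omega_n^2}\left(\frac{\Omega_p^{n+p}(K)}{n^{n+p}V^{n-p}(K)}\right)^{\frac1p},\qquad
\I_\infty(K)=\frac{V(K)V(K^\circ)}{\omega_n^2}.$$
For centered $K$ and $1\leq p\leq\infty$ one has
\begin{equation}\label{e: inequality}
\I_p(K)\leq1,\quad\text{with equality only for origin-centered ellipsoids.}
\end{equation}
For $p=1$ this is Blaschke's affine isoperimetric inequality, and for $p=\infty$ it is the Blaschke-Santal\'o inequality. Their equality cases are due to C.M. Petty \cite{Petty}; see also \cite{MP}. The case $1<p<\infty$ is due to Lutwak \cite{Lutwak}. For $p>1$ some centering is needed, as translates of $B$ show.

We use two distances. The Hausdorff distance is $\dH(K,L)=\max_{\Sp}|h_K-h_L|$, where $h_K$ is the support function of $K$. The Banach-Mazur distance $\dBM(K,B)$ is the least $\lambda\geq1$ for which there is an ellipsoid $\mathcal{E}\subseteq K$ such that $K$ lies in a translate of $\lambda\mathcal{E}$.

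The earlier stability results bound $\dBM(K,B)-1$ by a power of $\varepsilon$ when $\I_p(K)\geq1-\varepsilon$. For $n\geq3$, K.J. B\"or\"oczky \cite{B} obtained the exponent $\frac1{6n}$, and K. Ball and B\"or\"oczky \cite{BB} raised it to $\frac1{3(n+1)}$. Both results carry logarithmic factors, and both exponents double for origin-symmetric bodies. B\"or\"oczky also observed that for $p=\infty$ no exponent above $\frac2{n+1}$ is possible. In the plane, M.N. Ivaki \cite{Iv1} used the affine normal flow to obtain the exponent $\frac3{10}$ for origin-symmetric bodies. In \cite{Iv2} he improved this, and bounds of B\"or\"oczky and E. Makai, to $\frac12$ for origin-symmetric bodies and $\frac14$ for general ones. Recently B\"or\"oczky, K. Patsalos and C. Saroglou \cite{BPS} proved, for origin-symmetric bodies in $\mathbb{R}^n$, a bound of order $\varepsilon^{1/2}$ for the volume of the symmetric difference with an ellipsoid. For such bodies this gives the Banach-Mazur exponent $\frac1{n+1}$. In \cite{BB,B,BPS,Iv2} the estimates for finite $p$ are deduced from the case $p=\infty$. We will see that for $n\geq3$ this route cannot give the optimal order.

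For $1\leq p\leq\infty$ and $0<\varepsilon\leq\frac12$ define, with the usual conventions when $p=\infty$,
$$\Psi_{n,p}(\varepsilon)=
\begin{cases}
\varepsilon^{\frac12},& n=2,\\[2pt]
\big(\varepsilon\log(1+\min\{p,\varepsilon^{-1}\})\big)^{\frac12},& n=3,\\[2pt]
\min\big\{p^{\frac14}\varepsilon^{\frac12},\ \varepsilon^{\frac25}\big\},& n=4,\\[2pt]
\min\Big\{\big(p\varepsilon\log\big(2+\tfrac1{p^3\varepsilon}\big)\big)^{\frac12},\ \varepsilon^{\frac13}\Big\},& n=5,\\[4pt]
\min\big\{(p\varepsilon)^{\frac2{n-1}},\ \varepsilon^{\frac2{n+1}}\big\},& n\geq6.
\end{cases}$$

\begin{theorem}[Main Theorem]\label{thm: main}
Let $n\geq2$. There are constants $c_n,C_n>0$, depending only on $n$, such that the following holds for all $1\leq p\leq\infty$ and $0<\varepsilon\leq\frac12$.
\begin{enumerate}
\item[(a)] If $K$ is a centered convex body of volume $\omega_n$ with $\I_p(K)\geq1-\varepsilon$, then there is $T\in SL(n)$ such that
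$$\dH(TK,B)\leq C_n\Psi_{n,p}(\varepsilon)\qquad\text{and}\qquad V(TK\triangle B)\leq C_n\varepsilon^{\frac12}.$$
Moreover, $\dBM(K,B)\leq1+C_n\Psi_{n,p}(\varepsilon)$.
\item[(b)] There is a smooth, origin-symmetric convex body of revolution $K$ with
$$\I_p(K)\geq1-\varepsilon\qquad\text{and}\qquad\dBM(K,B)\geq1+c_n\Psi_{n,p}(\varepsilon).$$
\end{enumerate}
\end{theorem}

Thus, as $\varepsilon\to0$ with $p$ fixed, the optimal order is
$$\begin{cases}
\varepsilon^{\frac12},& n\leq4,\\
(\varepsilon|\log\varepsilon|)^{\frac12},& n=5,\\
\varepsilon^{\frac2{n-1}},& n\geq6,
\end{cases}\quad\text{if }p<\infty,\qquad\qquad
\begin{cases}
\varepsilon^{\frac12},& n=2,\\
(\varepsilon|\log\varepsilon|)^{\frac12},& n=3,\\
\varepsilon^{\frac2{n+1}},& n\geq4,
\end{cases}\quad\text{if }p=\infty.$$
In particular, B\"or\"oczky's upper limit $\frac2{n+1}$ for the Blaschke-Santal\'o inequality is achieved exactly when $n\geq4$. The volume estimate in (a) removes the symmetry assumption from the estimate of \cite{BPS}. Unlike there, our constant $C_n$ is not explicit, because one step uses compactness.

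The inequality \eqref{e: inequality} also holds for $-n<p<1$, $p\neq0$, as shown by E. Werner and D. Ye \cite{WY}; here $\I_p(K)=0$ if $p<0$ and $\Omega_p(K)=\infty$. The main theorem settles this range as well, and no centering is required.

\begin{corollary}\label{cor}
Let $-n<p\leq1$, $p\neq0$, and $0<\varepsilon\leq\frac12$. If the origin is interior to $K$ and $\I_p(K)\geq1-\varepsilon$, then $\dBM(K,B)\leq1+C_n\Psi_{n,1}(\varepsilon)$. Some such $K$ satisfies $\dBM(K,B)\geq1+c_{n,p}\Psi_{n,1}(\varepsilon)$, where $c_{n,p}>0$ depends only on $n$ and $p$.
\end{corollary}

The proof splits the deficit into two parts. The first is the deficit of the volume product. We show that it controls $h_K-1$ in the Sobolev space $H^1(\Sp)$. The argument uses spherical harmonics, as in B. Fuglede's work \cite{Fuglede} on the Euclidean isoperimetric inequality, where the orders listed above for $p=\infty$ also occur. Since $K$ need not be close to $B$ in $\mathcal{C}^2$, we cannot use the second variation directly. Instead we run the Hopf-Lax flow, which is familiar in functional inequalities from \cite{BGL}, to find a function of small energy between the radial function and the support function.

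The second part is the deficit in H\"older's inequality, by which Lutwak compared $\I_p$ with $\I_\infty$; Werner \cite{Werner} interpreted this quantity as a R\'enyi divergence. It controls the surface area measure of $K$ in the Hellinger distance. We convert the two bounds into a uniform estimate by the level set method of G. Stampacchia \cite{Stampacchia} and G. Talenti \cite{Talenti}, using the first at large scales and the second at small scales. Related sharp uniform estimates for the Monge-Amp\`ere equation, in terms of total variation, were obtained by T. Jin, X. Tu and J. Xiong \cite{JTX}; we do not use them.

\section{Optimal stability of the $p$-affine isoperimetric inequality}

In this section $m=n-1$, and $c,C$ are positive constants which depend only on $n$ and may change from line to line. We write $X\asymp Y$ if $cY\leq X\leq CY$. The sphere $\Sp$ carries its standard metric $\bar g$, distance $\dist$, connection $\nabla$ and invariant probability measure $\sigma$. Integrals are over $\Sp$ unless indicated otherwise, and $\|\cdot\|$ is the norm of $L^2(\sigma)$. We put $\overline{w}=\int w\,d\sigma$ and $\Var w=\|w-\overline{w}\|^2$ for a function $w$.

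All bodies contain the origin in their interior. We denote by $h$ and $\rho$ the support and radial functions of $K$, and by $S$ its surface area measure divided by $n\omega_n$. Let $S=f\sigma+S^{\perp}$ be the Lebesgue decomposition of $S$. Then
\begin{equation}\label{e: volumes}
\frac{V(K)}{\omega_n}=\int\rho^n\,d\sigma=\int h\,dS,\qquad \frac{V(K^\circ)}{\omega_n}=\int h^{-n}\,d\sigma.
\end{equation}
For these and other standard facts on convex bodies we refer to \cite{Schneider}.

\subsection{Preliminaries}

We call $K$ \emph{normalized} if it is centered, $V(K)=\omega_n$, and the inertia matrix $\int_Kx\otimes x\,dx$ is a multiple of the identity. Every centered body of volume $\omega_n$ has a normalized image under $SL(n)$.

\begin{lemma}[Qualitative stability]\label{lem: compact}
Every normalized $K$ satisfies $cB\subseteq K\subseteq CB$. For each $\delta_0>0$ there is $\varepsilon_0=\varepsilon_0(n,\delta_0)>0$ such that every normalized $K$ with $\I_\infty(K)\geq1-\varepsilon_0$ satisfies $\dH(K,B)\leq\delta_0$.
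\end{lemma}
\begin{proof}
A body with centroid at the origin satisfies $-K\subseteq nK$. This property passes to the polar body, so it holds for all centered bodies. John's theorem, applied to the convex hull of $K\cup(-K)$, gives $M\in GL(n)$ with $\frac1nB\subseteq MK\subseteq\sqrt nB$. Hence $|\det M|\asymp1$, and the eigenvalues of the inertia matrix of $MK$ are $\asymp1$. That matrix is a multiple of $MM^t$. So the singular values of $M$ are $\asymp1$, which proves the first claim.

By the Blaschke selection theorem, the normalized bodies therefore form a compact set. On this set $\I_\infty$ is continuous, and by \eqref{e: inequality} it attains its maximum $1$ only at $B$.
\end{proof}

Suppose for the moment that $K$ is smooth with positive curvature. Then $W=\nabla^2h+h\bar g$ is a positive definite Codazzi tensor. Let $F_j$ be the $j$-th elementary symmetric function of its eigenvalues, divided by $\binom mj$, so that $F_0=1$ and $F_m=f$. For $1\leq j\leq m$ the Newton tensor $A_j=\frac1j\,\partial F_j/\partial W$ is positive definite and divergence free (cf. \cite{Reilly}), and
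$$\operatorname{tr}(A_jW)=F_j,\qquad \operatorname{tr}A_j=F_{j-1},\qquad A_1=\tfrac1m\bar g.$$
Hence $F_j-hF_{j-1}=\operatorname{div}(A_j\nabla h)$, and for $\phi\in\mathcal{C}^1(0,\infty)$ we get
\begin{equation}\label{e: parts}
\int\phi(h)(F_j-hF_{j-1})\,d\sigma=-\int\phi'(h)A_j(\nabla h,\nabla h)\,d\sigma.
\end{equation}

\begin{lemma}[Energy inequalities]\label{lem: energy}
Let $K$ be an arbitrary convex body with the origin in its interior, and let $\psi\in\mathcal{C}^1(0,\infty)$ be nonnegative. If $\psi$ is nondecreasing, then
\begin{equation}\label{e: energy1}
\frac1m\int\psi'(h)h^{m-1}|\nabla h|^2\,d\sigma\leq\int\psi(h)\,(h^md\sigma-dS).
\end{equation}
If $\psi$ is nonincreasing, then
\begin{equation}\label{e: energy2}
\frac1m\int|\psi'(h)|h^{-1}|\nabla h|^2\,d\sigma\leq\int\psi(h)h^{-m}\,(dS-h^md\sigma).
\end{equation}
\end{lemma}
\begin{proof}
First let $K$ be smooth with positive curvature. If $\psi$ is nondecreasing, use \eqref{e: parts} with the nondecreasing function $\phi(t)=\psi(t)t^{m-j}$, and sum over $j=1,\dots,m$. The left-hand sides telescope to $\int\psi(h)(f-h^m)\,d\sigma$. All right-hand sides are nonpositive, and the one with $j=1$ is at most $-\frac1m\int\psi'(h)h^{m-1}|\nabla h|^2d\sigma$. This gives \eqref{e: energy1}.

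If $\psi$ is nonincreasing, take the nonincreasing function $\phi(t)=\psi(t)t^{-j}$. Now the left-hand sides add up to $\int\psi(h)(h^{-m}f-1)\,d\sigma$. All right-hand sides are nonnegative, and the one with $j=1$ is at least the left-hand side of \eqref{e: energy2}.

A general $K$ is a Hausdorff limit of smooth bodies with positive curvature. Their support functions converge uniformly, the gradients converge boundedly almost everywhere, and the surface area measures converge weakly. Both inequalities pass to the limit.
\end{proof}

\begin{lemma}[Stability of the volume product]\label{lem: product}
There is $\delta_0=\delta_0(n)\in(0,\frac12)$ such that every normalized $K$ with $\dH(K,B)\leq\delta_0$ satisfies
$$\|\rho-1\|^2+\|h-1\|^2+\|\nabla h\|^2\leq C\log\frac1{\I_\infty(K)}.$$
\end{lemma}
\begin{proof}
Let $\delta=\dH(K,B)$, $u=\log h$ and $v=\log\rho$. Then $-2\delta\leq v\leq u\leq2\delta$. Put
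$$D=\int(u-v)\,d\sigma\in[0,4\delta].$$

\emph{Step 1. There is a Lipschitz function $\varphi$ with $v\leq \varphi\leq u$ and $\|\nabla \varphi\|^2\leq3D$.}
For $0<t\leq\frac23$ define
$$v_t(x)=\max_{y\in\Sp}\Big(v(y)-\frac{\dist(x,y)^2}{2t}\Big)\geq v(x).$$
Let $y$ be a maximizer and $\ell=\dist(x,y)$. Then $\ell^2\leq8t\delta\leq6\delta$. If $\delta_0$ is small, it follows that $\log\cos\ell\geq-\frac34\ell^2\geq-\frac{\ell^2}{2t}$. Since $\rho(y)y\in K$, we have $h(x)\geq\rho(y)\cos\ell$, and therefore $u(x)\geq v_t(x)$.

The function $(t,x)\mapsto v_t(x)$ is locally Lipschitz, hence differentiable almost everywhere. At a point $(t,x)$ of differentiability it is touched from below by $(t',x')\mapsto v(y)-\dist(x',y)^2/(2t')$, which is smooth near $(t,x)$. So $\partial_tv_t=\frac{\ell^2}{2t^2}=\frac12|\nabla v_t|^2$ there. Integrating, and using $v\leq v_t\leq u$, we obtain
$$\int_0^{2/3}\|\nabla v_t\|^2\,dt\leq2D.$$
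Thus we can take $\varphi=v_t$ for a suitable $t$.

\emph{Step 2. We have}
\begin{equation}\label{e: variance}
\max\{\Var u,\Var v\}\leq\Big(\frac1{n+1}+C\sqrt\delta\Big)D.
\end{equation}
Indeed, $v\leq \varphi\leq u$ gives
\begin{equation}\label{e: close}
\max\{\|u-\varphi\|^2,\|v-\varphi\|^2\}\leq\|u-v\|^2\leq4\delta D.
\end{equation}
By the Poincar\'e inequality $\Var \varphi\leq CD$, and so $\Var u+\Var v\leq CD$.

Let $Y$ be a spherical harmonic of degree $1$ or $2$ with $\|Y\|=1$. We write the normalization of $K$ in polar coordinates. In degree $2$ it gives $\int e^{(n+2)(v-\overline v)}Y\,d\sigma=0$. In degree $1$ it gives
$$\int e^{(n+1)(v-\overline v)}Y\,d\sigma=0\qquad\text{or}\qquad\int e^{-(n+1)(u-\overline u)}Y\,d\sigma=0,$$
according as the origin is the centroid of $K$ or of $K^\circ$. Expand the exponential to first order, with quadratic remainder. Since $\overline Y=0$ and $|Y|\leq C$, one of $|\int vY\,d\sigma|$ and $|\int uY\,d\sigma|$ is at most $CD$. By \eqref{e: close} and $D\leq4\delta$, we get $|\int \varphi Y\,d\sigma|\leq C\sqrt{\delta D}$.

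On spherical harmonics of degree $k\geq3$ the eigenvalue of $-\Delta$ is $k(k+n-2)\geq3(n+1)$. Consequently
$$\Var \varphi\leq\frac{\|\nabla \varphi\|^2}{3(n+1)}+C\delta D\leq\Big(\frac1{n+1}+C\delta\Big)D.$$
Together with \eqref{e: close}, this proves \eqref{e: variance}.

\emph{Step 3. Conclusion.} Taylor's formula gives
\begin{equation}\label{e: taylor}
\begin{split}
\log\int e^{nv}d\sigma&\leq n\overline v+\tfrac{n^2}2(1+C\delta)\Var v,\\
\log\int e^{-nu}d\sigma&\leq-n\overline u+\tfrac{n^2}2(1+C\delta)\Var u.
\end{split}
\end{equation}
We add these inequalities and use \eqref{e: volumes} and \eqref{e: variance}. As $n-\frac{n^2}{n+1}\geq\frac23$, for small $\delta_0$ we find
\begin{equation}\label{e: D}
\log\I_\infty(K)\leq\Big(-n+\frac{n^2}{n+1}+C\sqrt\delta\Big)D\leq-\frac D2.
\end{equation}
Since $\int e^{nv}d\sigma=1$, Jensen's inequality and \eqref{e: taylor} show that $-CD\leq\overline v\leq0$. Also $\overline u=\overline v+D$. Hence $\|u\|^2+\|v\|^2\leq CD$, and so $\|h-1\|^2+\|\rho-1\|^2\leq CD$. Finally, \eqref{e: energy1} with $\psi(t)=t$ and \eqref{e: volumes} give
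$$\|\nabla h\|^2\leq C\int(h^n-\rho^n)\,d\sigma\leq CD.$$
The lemma now follows from \eqref{e: D}.
\end{proof}

We turn to the second part of the deficit. By a theorem of Hug \cite{Hug}, for $0<p<\infty$ and every convex body with the origin in its interior,
$$\Omega_p(K)=n\omega_n\int f^{\frac n{n+p}}h^{-\frac{n(p-1)}{n+p}}\,d\sigma.$$
In view of \eqref{e: volumes}, this can be written as
\begin{equation}\label{e: split}
\I_p(K)=\I_\infty(K)\Big(\int a^\theta b^{1-\theta}d\sigma\Big)^{\frac1{1-\theta}},
\end{equation}
where
$$\theta=\frac n{n+p},\qquad a=\frac{hf}{\int h\,dS},\qquad b=\frac{h^{-n}}{\int h^{-n}d\sigma}.$$
Note that $\overline a\leq1=\overline b$. So H\"older's inequality gives $\I_p\leq\I_\infty$.

\begin{lemma}[Integral estimates]\label{lem: integral}
Let $1\leq p\leq\infty$ and $0<\varepsilon\leq\frac12$, and let $K$ be normalized with $\I_p(K)\geq1-\varepsilon$. Then
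\begin{equation}\label{e: H1}
\|\rho-1\|^2+\|h-1\|^2+\|\nabla h\|^2\leq C\varepsilon.
\end{equation}
If $p<\infty$, then also
\begin{equation}\label{e: hellinger}
\|\sqrt f-1\|^2+S^\perp(\Sp)\leq Cp\varepsilon.
\end{equation}
\end{lemma}
\begin{proof}
Take $\delta_0$ from Lemma \ref{lem: product} and the corresponding $\varepsilon_0$ from Lemma \ref{lem: compact}. We have $\I_\infty(K)\geq1-\varepsilon$. If $\varepsilon\leq\varepsilon_0$, these two lemmas give \eqref{e: H1}. If $\varepsilon>\varepsilon_0$, then \eqref{e: H1} follows from $K\subseteq CB$.

Let $p<\infty$. For $\theta\leq\frac12$, the inequality of weighted arithmetic and geometric means gives
$$a^\theta b^{1-\theta}\leq2\theta\sqrt{ab}+(1-2\theta)b=\theta a+(1-\theta)b-\theta(\sqrt a-\sqrt b)^2.$$
For $\theta\geq\frac12$ we exchange the roles of $a$ and $b$. In both cases
$$\int a^\theta b^{1-\theta}d\sigma\leq1-\theta(1-\theta)H,\qquad\text{where } H=1-\overline a+\|\sqrt a-\sqrt b\|^2.$$
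By \eqref{e: split} and $\I_\infty(K)\leq1$, we get $1-\varepsilon\leq e^{-\theta H}$. Hence $H\leq Cp\varepsilon$.

Now $h\asymp1$, $a=hf$ and $b=h^{-n}/\I_\infty(K)$. Therefore $S^\perp(\Sp)\leq C\int h\,dS^\perp=C(1-\overline a)$, and
$$|\sqrt f-1|\leq C|\sqrt a-\sqrt h|\leq C\big(|\sqrt a-\sqrt b|+|h-1|+\varepsilon\big).$$
These bounds and \eqref{e: H1} prove \eqref{e: hellinger}.
\end{proof}

The function $\Psi_{n,p}$ enters both halves of the main theorem through the same sum. Given $1\leq p\leq\infty$ and $0<\varepsilon\leq\frac12$, put
\begin{equation}\label{e: scales}
r_k=2^{-\frac km},\quad q_k=r_k^{m-4}\Big(r_k^2+\frac1p\Big),\quad N=\max\{k\geq0:\ r_k^4q_k\geq\varepsilon\},\quad\Lambda=\sum_{k=0}^N\frac1{q_k}.
\end{equation}
The sequence $r_k^4q_k$ decreases to $0$ from $q_0\in[1,2]$. So $N$ is well defined and $\Lambda\geq\frac12$. Note also that $q_{k+1}\asymp q_k$.

\begin{lemma}[The order of stability as a sum]\label{lem: sum}
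We have $\sqrt{\varepsilon\Lambda}\asymp\Psi_{n,p}(\varepsilon)$.
\end{lemma}
\begin{proof}
Let $r=r_N$ and $s=\max\{r,p^{-1/2}\}$. Since $r^m(r^2+\frac1p)\asymp\varepsilon$,
$$r\asymp\min\big\{\varepsilon^{\frac1{m+2}},(p\varepsilon)^{\frac1m}\big\},\qquad s\asymp\max\big\{\varepsilon^{\frac1{m+2}},p^{-\frac12}\big\}.$$
We have $1/q_k\asymp r_k^{2-m}$ if $r_k\geq s$. If $r\leq r_k<s$, then $s=p^{-1/2}$ and $1/q_k\asymp s^{-2}r_k^{4-m}$. Summing these geometric progressions, we find
$$\Lambda\asymp1,\qquad\log\frac2s,\qquad\frac1s,\qquad\frac1{s^2}\log\frac{2s}r\qquad\text{for } m=1,2,3,4,\text{ respectively}.$$
For $m\geq5$ we find $\Lambda\asymp1/q_N\asymp r^4/\varepsilon$. This proves the claim for $m\neq4$.

Let $m=4$. If $p^3\varepsilon\geq1$, then $r\asymp s\asymp\varepsilon^{1/6}$, so $\varepsilon\Lambda\asymp\varepsilon^{2/3}$. If $p^3\varepsilon\leq1$, then $s\asymp p^{-1/2}$ and $s/r\asymp(p^3\varepsilon)^{-1/4}$, so $\varepsilon\Lambda\asymp p\varepsilon\log(2+\frac1{p^3\varepsilon})$. In each case the value found is, up to a constant, the smaller of the two.
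\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of part (a)]
Choose $T\in SL(n)$ so that $TK$ is normalized, and write $K$ for $TK$. By \eqref{e: H1},
$$V(K\triangle B)=\omega_n\int|\rho^n-1|\,d\sigma\leq C\sqrt\varepsilon.$$
Let $\delta=\dH(K,B)$. As $h\geq c$, we have $\dBM(K,B)\leq\max h/\min h\leq1+C\delta$. By Lemma \ref{lem: sum}, it remains to prove that
\begin{equation}\label{e: goal}
\delta\leq C\sqrt{\varepsilon\Lambda}.
\end{equation}
If $\delta>\frac12$, then Lemma \ref{lem: compact} gives $\varepsilon\geq c$ and $\delta\leq C$, and \eqref{e: goal} holds. So assume $0<\delta\leq\frac12$. Choose the sign in $w=\pm(h-1)$ so that $\max w=\delta$.

\emph{Step 1. The energy between two levels.} Let $\mu=|f-h^m|\sigma+S^\perp$ be the total variation measure of $S-h^m\sigma$. We claim that for $t<t'$
\begin{equation}\label{e: levels}
\int_{\{t<w<t'\}}|\nabla w|^2d\sigma\leq C(t'-t)\,\mu(\{w>t\}).
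\end{equation}
Let $\chi:\mathbb{R}\to[0,1]$ be continuous and vanish outside $(t,t')$, and put $\psi(\tau)=\int_{-\infty}^{\pm(\tau-1)}\chi$. Then $\psi$ is monotone, $|\psi'(h)|=\chi(w)$, and $0\leq\psi(h)\leq(t'-t)\mathbf{1}_{\{w>t\}}$. Since $\frac12\leq h\leq\frac32$, Lemma \ref{lem: energy} gives
$$\int\chi(w)|\nabla w|^2d\sigma\leq C(t'-t)\mu(\{w>t\}).$$
Letting $\chi$ increase to the indicator function of $(t,t')$ proves \eqref{e: levels}.

\emph{Step 2. Two estimates at each scale.} For $k\geq1$ define
$$t_k=\min\{t:\ \sigma(\{w>t\})\leq2^{-k}\},\qquad U_k=\{w>t_k\},\qquad\tau_k=t_{k+1}-t_k\geq0,$$
and let $E_k$ be the integral of $|\nabla w|^2$ over $\{t_k<w<t_{k+1}\}$. Recall that $2^{-k}=r_k^m$. For $t_k<t<t_{k+1}$ we have $\frac12r_k^m\leq\sigma(\{w>t\})\leq r_k^m\leq\frac12$. By the isoperimetric inequality on $\Sp$, the perimeter of $\{w>t\}$ is then at least $cr_k^{m-1}$. The coarea formula and the Cauchy-Schwarz inequality give
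$$c\,\tau_kr_k^{m-1}\leq\int_{\{t_k<w<t_{k+1}\}}|\nabla w|\,d\sigma\leq(r_k^mE_k)^{\frac12}.$$
That is,
\begin{equation}\label{e: large}
r_k^{m-2}\tau_k^2\leq CE_k.
\end{equation}
By \eqref{e: levels} we have $E_k\leq C\tau_k\mu(U_k)$, so $r_k^{m-2}\tau_k\leq C\mu(U_k)$. Squaring and dividing by $r_k^m$, we obtain
\begin{equation}\label{e: small}
r_k^{m-4}\tau_k^2\leq C\,2^k\mu(U_k)^2.
\end{equation}

\emph{Step 3. Summation over the scales.} We show that
\begin{equation}\label{e: weighted}
\sum_{k=1}^Nq_k\tau_k^2\leq C\varepsilon.
\end{equation}
If $r_k^2\geq\frac1p$, then $q_k\leq2r_k^{m-2}$. By \eqref{e: large} and \eqref{e: H1}, such indices contribute at most $C\sum_kE_k\leq C\varepsilon$. This settles the case $p=\infty$.

Let $p<\infty$, and let $J$ be the set of $k\in\{1,\dots,N\}$ with $r_k^2<\frac1p$. Since $|f-1|\leq2|\sqrt f-1|+(\sqrt f-1)^2$, we have $\mu\leq G\sigma+\nu$, where
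$$G=2|\sqrt f-1|+|h^m-1|,\qquad\nu=(\sqrt f-1)^2\sigma+S^\perp.$$
Lemma \ref{lem: integral} gives $\|G\|^2+\nu(\Sp)\leq Cp\varepsilon$. Let $\gamma_j$ be the $L^2$ norm of $G$ on $U_j\setminus U_{j+1}$. Since $\sigma(U_j)\leq2^{-j}$,
$$2^{\frac k2}\int_{U_k}G\,d\sigma\leq\sum_{j\geq k}2^{-\frac{j-k}2}\gamma_j.$$
By Young's inequality for convolutions of sequences,
$$\sum_{k\geq1}2^k\Big(\int_{U_k}G\,d\sigma\Big)^2\leq C\sum_{j\geq1}\gamma_j^2\leq C\|G\|^2\leq Cp\varepsilon.$$
For $k\in J$ we have $q_k\leq\frac2pr_k^{m-4}$, and thus $\varepsilon\leq r_k^4q_k\leq\frac2p2^{-k}$. It follows that $\sum_{k\in J}2^k\leq\frac4{p\varepsilon}$. Now \eqref{e: small} yields
$$\sum_{k\in J}q_k\tau_k^2\leq\frac Cp\sum_{k\in J}2^k\mu(U_k)^2\leq\frac Cp\Big(p\varepsilon+\frac{\nu(\Sp)^2}{p\varepsilon}\Big)\leq C\varepsilon.$$
This proves \eqref{e: weighted}.

Since $\sigma(\{w\geq t_1\})\geq\frac12$, we have $t_1\leq\sqrt2\|w\|\leq C\sqrt\varepsilon$. By \eqref{e: weighted} and the Cauchy-Schwarz inequality,
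\begin{equation}\label{e: quantile}
t_{N+1}=t_1+\sum_{k=1}^N\tau_k\leq C\sqrt{\varepsilon\Lambda}.
\end{equation}

\emph{Step 4. Below the last scale.} Wherever $h$ is differentiable, $\nabla h(x)+h(x)x$ belongs to $K\subseteq(1+\delta)B$. Hence $|\nabla h|^2\leq(1+\delta)^2-(1-\delta)^2=4\delta$, and $w$ is $2\sqrt\delta$-Lipschitz. So $U_{N+1}$ contains the open geodesic ball of radius $(\delta-t_{N+1})/(2\sqrt\delta)$ about a maximum point of $w$. As $\sigma(U_{N+1})\leq r_{N+1}^m\leq\frac12$, this radius is at most $Cr_{N+1}$. By the definition of $N$,
$$r_{N+1}^4<\frac\varepsilon{q_{N+1}}\leq\frac{C\varepsilon}{q_N}\leq C\varepsilon\Lambda.$$
Combining this with \eqref{e: quantile}, we conclude that
$$\delta\leq t_{N+1}+C\sqrt\delta\,r_{N+1}\leq C\sqrt{\varepsilon\Lambda}+C\sqrt\delta\,(\varepsilon\Lambda)^{\frac14}\leq C\sqrt{\varepsilon\Lambda}+\frac\delta2.$$
This is \eqref{e: goal}.
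\end{proof}

\begin{proof}[Proof of part (b)]
We keep the notation \eqref{e: scales} and write $x=(x',x_n)\in\mathbb{R}^{n-1}\times\mathbb{R}$. Fix a smooth $\zeta:[0,\infty)\to[0,1]$ which equals $1$ on $[0,\frac{r_1}2]$ and $0$ on $[\frac12,\infty)$. For a small $\eta=\eta(n)>0$ define, on $\Sp$,
$$w(x)=\sum_{k=0}^N\alpha_k\,\zeta\Big(\frac{|x'|}{r_k}\Big),\qquad\alpha_k=\frac\eta{q_k}\sqrt{\frac\varepsilon\Lambda}.$$
The constants $C$ below do not depend on $\eta$.

\emph{Step 1. Convexity.} The derivatives of the $k$-th summand vanish outside $Z_k=\{r_{k+1}<2|x'|<r_k\}$. These sets are disjoint, and $\sigma(Z_k)\leq Cr_k^m$. On $Z_k$ we have $|\nabla w|\leq C\alpha_k/r_k$ and $|\nabla^2w|\leq C\alpha_k/r_k^2$. For $k\leq N$, the inequalities $\Lambda\geq1/q_k$ and $\varepsilon\leq r_k^4q_k$ give $\alpha_k\leq\eta r_k^2$. Hence $\|w\|_{\mathcal{C}^2}\leq C\eta$. For small $\eta$, therefore, $h=1+w$ is the support function of a smooth, origin-symmetric body of revolution $K$ with positive curvature.

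\emph{Step 2. The deficit.} Since $w$ vanishes on $\{|x'|\geq\frac12\}$, the Poincar\'e inequality gives $\|w\|\leq C\|\nabla w\|$. Thus
\begin{equation}\label{e: example}
\|w\|^2+\|\nabla w\|^2+\frac1p\|\nabla^2w\|^2\leq C\sum_{k=0}^Nq_k\alpha_k^2=C\eta^2\varepsilon.
\end{equation}
Apply \eqref{e: parts} with $\phi(t)=t^{n-j}$ and sum over $j$. The tensors $A_j$ are bounded by $C$, so $\int h\,dS\geq\int h^nd\sigma-C\|\nabla w\|^2$. Since $\int h^nd\sigma\int h^{-n}d\sigma\geq1$, we obtain
\begin{equation}\label{e: example product}
\I_\infty(K)\geq1-C\eta^2\varepsilon.
\end{equation}

Let $p<\infty$, and put $z=a/b$ in the notation of \eqref{e: split}. Here $\int zb\,d\sigma=\int b\,d\sigma=1$. From the pointwise bound $|hf-1|+|h^{-n}-1|\leq C(|w|+|\nabla^2w|)$ we get $\frac12\leq z\leq2$ for small $\eta$, and
\begin{equation}\label{e: chi}
X:=\int(z-1)^2b\,d\sigma\leq C\big(\|w\|^2+\|\nabla^2w\|^2\big)\leq Cp\eta^2\varepsilon.
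\end{equation}
By Taylor's formula, $z^\theta\geq1+\theta(z-1)-2\theta(1-\theta)(z-1)^2$. Integrating against $b\,d\sigma$ and using Bernoulli's inequality, we find
$$\Big(\int a^\theta b^{1-\theta}d\sigma\Big)^{\frac1{1-\theta}}\geq\big(1-2\theta(1-\theta)X\big)^{\frac1{1-\theta}}\geq1-2\theta X\geq1-C\eta^2\varepsilon.$$
By \eqref{e: split} and \eqref{e: example product}, we have $\I_p(K)\geq1-\varepsilon$ once $\eta=\eta(n)$ is small enough.

\emph{Step 3. The distance from ellipsoids.} Let $\lambda=\dBM(K,B)$. As $K$ is origin-symmetric, there is an origin-centered ellipsoid $\mathcal{E}$ with $\mathcal{E}\subseteq K\subseteq\lambda\mathcal{E}$. The quadratic form $Q=h_{\mathcal{E}}^2$ satisfies $Q\leq h^2\leq\lambda^2Q$. Let $e_1,\dots,e_n$ be the standard basis and $y_\pm=(e_1\pm e_n)/\sqrt2$. Then $h(e_1)=h(y_\pm)=1$ and $h(e_n)=1+\sum_k\alpha_k=1+\eta\sqrt{\varepsilon\Lambda}$. By the parallelogram law,
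$$1+\big(1+\eta\sqrt{\varepsilon\Lambda}\big)^2\leq\lambda^2\big(Q(e_1)+Q(e_n)\big)=\lambda^2\big(Q(y_+)+Q(y_-)\big)\leq2\lambda^2.$$
Hence $\lambda\geq1+\frac\eta2\sqrt{\varepsilon\Lambda}$, and Lemma \ref{lem: sum} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
With $\beta=\frac p{n+p}$, the definition of $\I_p$ reads
$$\I_p(K)=\frac{V^2(K)}{\omega_n^2}\left(\int_{\partial K}\Big(\frac{\mathcal{K}}{\langle x,\mathbf{N}_K\rangle^{n+1}}\Big)^\beta\,\frac{\langle x,\mathbf{N}_K\rangle\,d\mu_{\partial K}}{nV(K)}\right)^{\frac1\beta}.$$
The last factor is a power mean with respect to a probability measure, and $\beta$ increases with $p>-n$. Hence $\I_1(K)\geq\I_p(K)\geq1-\varepsilon$. Both $\I_1$ and $\dBM(\cdot,B)$ are invariant under translations and dilations, so the upper bound follows from Theorem \ref{thm: main}(a) with $p=1$.

For the lower bound, take the body constructed above for $p=1$. It satisfies \eqref{e: example product}, and $X\leq C\eta^2\varepsilon$ by \eqref{e: chi}. It is smooth with positive curvature, so a change of variables by the Gauss map shows that \eqref{e: split} holds for the given $p$ as well. Since $\frac12\leq z\leq2$, Taylor's formula gives $|\int z^\theta b\,d\sigma-1|\leq C_{n,p}X$. If $\eta$ is small in terms of $n$ and $p$, then $\I_p(K)\geq1-\varepsilon$, while $\dBM(K,B)\geq1+c\eta\Psi_{n,1}(\varepsilon)$.
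\end{proof}

\begin{thebibliography}{99}

\bibitem{BB} K. Ball, K.J. B\"or\"oczky, \emph{Stability of some versions of the Pr\'ekopa-Leindler inequality}, Monatsh. Math. \textbf{163} (2011), 1--14.

\bibitem{BGL} S.G. Bobkov, I. Gentil, M. Ledoux, \emph{Hypercontractivity of Hamilton-Jacobi equations}, J. Math. Pures Appl. \textbf{80} (2001), 669--696.

\bibitem{B} K.J. B\"or\"oczky, \emph{Stability of the Blaschke-Santal\'o and the affine isoperimetric inequality}, Adv. Math. \textbf{225} (2010), 1914--1928.

\bibitem{BPS} K.J. B\"or\"oczky, K. Patsalos, C. Saroglou, \emph{On Ball's conjectured Santal\'o type inequality}, arXiv:2602.20325 (2026).

\bibitem{Fuglede} B. Fuglede, \emph{Stability in the isoperimetric problem for convex or nearly spherical domains in $\mathbb{R}^n$}, Trans. Amer. Math. Soc. \textbf{314} (1989), 619--638.

\bibitem{Groemer} H. Groemer, \emph{Stability of geometric inequalities}, Handbook of Convex Geometry, North-Holland, Amsterdam, 1993, 125--150.

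\bibitem{Hug} D. Hug, \emph{Contributions to affine surface area}, Manuscripta Math. \textbf{91} (1996), 283--301.

\bibitem{Iv1} M.N. Ivaki, \emph{On the stability of the $p$-affine isoperimetric inequality}, J. Geom. Anal. \textbf{24} (2014), 1898--1911; arXiv:1210.0256.

\bibitem{Iv2} M.N. Ivaki, \emph{Stability of the Blaschke-Santal\'o inequality in the plane}, Monatsh. Math. \textbf{177} (2015), 451--459.

\bibitem{JTX} T. Jin, X. Tu, J. Xiong, \emph{Extremal Alexandrov estimates: singularities, obstacles, and stability}, arXiv:2602.06468 (2026).

\bibitem{Lutwak} E. Lutwak, \emph{The Brunn-Minkowski-Firey theory II. Affine and geominimal surface areas}, Adv. Math. \textbf{118} (1996), 244--294.

\bibitem{MP} M. Meyer, A. Pajor, \emph{On the Blaschke-Santal\'o inequality}, Arch. Math. (Basel) \textbf{55} (1990), 82--93.

\bibitem{Petty} C.M. Petty, \emph{Affine isoperimetric problems}, Ann. New York Acad. Sci. \textbf{440} (1985), 113--127.

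\bibitem{Reilly} R.C. Reilly, \emph{Variational properties of functions of the mean curvatures for hypersurfaces in space forms}, J. Differential Geom. \textbf{8} (1973), 465--477.

\bibitem{Schneider} R. Schneider, \emph{Convex Bodies: The Brunn-Minkowski Theory}, second edition, Cambridge University Press, Cambridge, 2014.

\bibitem{Stampacchia} G. Stampacchia, \emph{Le probl\`eme de Dirichlet pour les \'equations elliptiques du second ordre \`a coefficients discontinus}, Ann. Inst. Fourier \textbf{15} (1965), 189--258.

\bibitem{Talenti} G. Talenti, \emph{Elliptic equations and rearrangements}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{3} (1976), 697--718.

\bibitem{Werner} E. Werner, \emph{R\'enyi divergence and $L_p$-affine surface area for convex bodies}, Adv. Math. \textbf{230} (2012), 1040--1059.

\bibitem{WY} E. Werner, D. Ye, \emph{New $L_p$ affine isoperimetric inequalities}, Adv. Math. \textbf{218} (2008), 762--780.

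\end{thebibliography}

\end{document}
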